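# Stability of the mass gap for the $\Phi^4_2$ model

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that, at every point of its high-temperature phase, the mass gap of the $\Phi^4_2$ model survives small polynomial perturbations. The perturbation may have arbitrarily high degree, may couple several fields, and need not respect any symmetry or correlation inequality. This follows from a general result for Wick-ordered stochastic reaction-diffusion systems in two dimensions, gradient or not: exponential synchronisation by noise, uniformly in the volume, is an open condition on the drift. The main step is a bootstrap which turns synchronisation into decay of fractional moments of the linearised flow, and hence into a finite-size criterion.

## Table of contents

1. Introduction and main results
2. Stochastic objects and local solutions
3. Energy and propagation estimates
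4. Fractional moments of the linearised flow
5. Localisation and the reference model
6. Proof of the mass gap

Appendix A. A product estimate

Appendix B. The equation on the torus

## 1 Introduction and main results

Fix $N\in\mathbb N$ and let $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$, where $L\geqslant20$ is an even integer. A polynomial $P\colon\mathbb R^N\to\mathbb R$ is *confining* if it has degree at least four and its homogeneous part of top degree is positive away from the origin. The corresponding $P(\Phi)_2$ measure is

$$\nu^P_L(\mathrm d\phi):=\frac1{\mathcal Z}\exp\Big(-\int_{\mathbb T_L}{:}P(\phi){:}\Big)\,\nu^{\rm free}_L(\mathrm d\phi).\tag{1.1}$$

Under $\nu_L^{\rm free}$ the $N$ components are independent centred Gaussian fields with covariance $(1-\Delta)^{-1}$. Wick ordering always uses the $L$-independent counterterm of the free field of unit mass on $\mathbb R^2$. For $N=1$ and $P(x)=\frac\lambda4x^4+\frac\mu2x^2$, the critical mass $\mu_c(\lambda)$ is the infimum of those $\mu$ for which the susceptibility $L^{-2}\nu_L^P(\langle\phi,1\rangle^2)$ is bounded in $L$.

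Let $\square_\alpha$ be the unit cell centred at $\alpha\in\mathbb Z^2$, and let $A$ be a union of $|A|<\infty$ cells. An *observable on $A$* is a function $f$ of finitely many smeared fields, with test functions supported in $A$, such that $|f|\leqslant1$ and $|f(\phi+\psi)-f(\phi)|\leqslant\|\psi\|_{L^2(A)}$. We write $d(A,A')$ for the $\ell^\infty$ distance on the torus or on the plane.

**Theorem 1.1.** *Let $\lambda_i>0$ and $\mu_i>\mu_c(\lambda_i)$ for $1\leqslant i\leqslant N$. Let $Q$ be a polynomial on $\mathbb R^N$ which is confining or has degree at most four, and set*

$$P(x)=\sum_{i=1}^N\Big(\frac{\lambda_i}4x_i^4+\frac{\mu_i}2x_i^2\Big)+\delta\,Q(x).$$

*There exist $\delta_0,c,C,L_0>0$ such that the following holds for all $\delta\in[0,\delta_0]$ and $L\geqslant L_0$.*

*(i) For all observables $f$ on $A$ and $f'$ on $A'$,*

$$|\mathrm{Cov}_{\nu_L^P}(f,f')|\leqslant C\,(|A|+|A'|)\,e^{-c\,d(A,A')}.\tag{1.2}$$

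*(ii) As $L\to\infty$, the measures $\nu_L^P$ converge on observables to a Euclidean invariant probability measure, which also satisfies (1.2).*

*(iii) The Langevin dynamic of $\nu^P_L$ has spectral gap at least $c$.*

The couplings $\lambda_i$ are arbitrary, and the masses $\mu_i$ may be arbitrarily close to critical. No sign or symmetry condition is imposed on the lower order terms of $Q$. The quartic polynomials may be replaced by any confining scalar polynomials of a common degree whose measures satisfy a volume-uniform logarithmic Sobolev inequality; see Proposition 5.2. We do not estimate $\delta_0$, and we do not prove a logarithmic Sobolev inequality for the perturbed measure.

Theorem 1.1 is deduced in Section 6 from a statement about the system

$$(\partial_t-\Delta)\Phi=-{:}F(\Phi){:}+\sqrt2\,\xi,\tag{1.3}$$

where $\xi$ is an $\mathbb R^N$-valued space-time white noise and $F\colon\mathbb R^N\to\mathbb R^N$ is a polynomial. The Langevin dynamic of (1.1) has $F(x)=x+\nabla P(x)$, but $F$ need not be a gradient. We call $F$ *coercive* if it has degree at least three and its homogeneous part of top degree satisfies $x\cdot F^{\rm top}(x)>0$ for $x\neq0$. The degree is then odd. Define

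$$\mathfrak D_{s,t}(\alpha):=\sup_{\Phi,\Phi'}\|\Phi_t-\Phi'_t\|_{L^2(\square_\alpha)},$$

where the supremum runs over all pairs of solutions of (1.3) on $(s,t]\times\mathbb T_L$ with the same noise. We call $F$ *synchronising* if there are $C,\gamma,L_0>0$ such that

$$\mathbb E\,\mathfrak D_{0,n}(\alpha)\leqslant Ce^{-\gamma n}\qquad\text{for all }n\in\mathbb N,\ L\geqslant L_0.\tag{1.4}$$

**Theorem 1.2.** *Let $F$ be coercive of degree $m$ and synchronising, and let $G$ be coercive of degree $m'\geqslant m$. There exists $\varepsilon_0>0$ such that $F+G_0+\delta G$ is synchronising whenever $\deg G_0\leqslant m$, $\delta\geqslant0$ and $|G_0|+\delta\leqslant\varepsilon_0$. Here $|G_0|$ is the largest modulus of a coefficient of $G_0$. The constants in (1.4) are uniform over these perturbations.*

**Proof.** Proposition 4.3 verifies the finite-size criterion of Proposition 4.1 for the perturbed drift. □

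A synchronising system forgets its boundary values as well as its initial data. This gives the following statement, which requires no growth condition at infinity.

**Theorem 1.3.** *Let $F$ be coercive and synchronising. There are $c,C>0$ and a Euclidean invariant probability measure $\nu$ such that every solution of (1.3) on $(0,\infty)\times\mathbb R^2$ and every observable $f$ on $A$ satisfy*

$$|\mathbb Ef(\Phi_t)-\nu(f)|\leqslant C|A|e^{-ct}.$$

*In particular, $\nu$ is the only possible stationary law on the plane. If $\nu_L$ are stationary laws on $\mathbb T_L$, then $\nu_L(f)\to\nu(f)$. The bound (1.2) holds for $\nu$ and, uniformly in $L$, for $\nu_L$.*

**Proof idea.** In a fixed time, (1.4) brings solutions close to each other but does not make them equal, so it cannot be iterated directly. The derivative of the flow can be iterated, by the chain rule. At strong coupling, however, rare events may make its moments grow. We therefore use moments of small order $p>0$, taken after a supremum over trajectories.

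Section 3 shows that these moments grow at some finite rate $\rho$. If $\rho\geqslant0$, the second derivative of the flow then grows at rate at most $2\rho$. Its oscillation decays at rate $\gamma$ by (1.4). Landau's inequality bounds a first derivative by the geometric mean of the oscillation and the second derivative. This improves $\rho$ to almost $\rho-\gamma/2$, at the price of a smaller $p$. After finitely many steps the rate is negative. A negative rate can be detected at a single finite time, and at a finite time the derivative depends continuously on the drift.

**Related literature.** Cluster expansions give a mass gap for $P(\Phi)_2$ models at weak coupling [GJS74], in a large external field [Spe74] and at low temperature [Imb81]. In each case one expands around Gaussian measures. Stochastic quantisation proofs at weak coupling appear in [DHYZ25] and [DG26], and the latter also covers the $O(N)$-invariant quartic interaction.

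Away from such regimes, the scalar quartic model is accessible through correlation inequalities [GRS75; MR76]. A uniform logarithmic Sobolev inequality for $\mu>\mu_c$ was proved in [BD24]. Ergodicity of the infinite-volume dynamic in that range was deduced in [BDW25] in two dimensions and in [PW26] in three. These inequalities are not available for general $P$. To our knowledge, stability of the gap under general perturbations of a strongly coupled theory was not known. Synchronisation on a fixed torus was obtained in [GT20] from order preservation.

**Comparison with [CDR18] and [DG26].** For lattice spins, stability follows from complete analyticity [DS87]. Holley [Hol85] showed that the exponentially ergodic regime of an attractive spin system is stable under attractive perturbations. Crawford and De Roeck [CDR18] allowed arbitrary small perturbations, and theirs is the closest result to Theorem 1.2. Their proof uses exact coalescence of discrete spins, and the fact that the perturbation acts only at rare space-time points. Neither is true for (1.3). The bootstrap of Section 4 replaces both, and does not require the reference dynamic to preserve an order.

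Our a priori bound on the linearised flow uses the method of Duch and Gubinelli [DG26]. Local Rayleigh quotients are summed along walks on a lattice of blocks, and their exponential moments are bounded by the Boué–Dupuis formula. The use of the convex hull of reachable states is also taken from that paper. There the method yields contraction, for a cubic drift at small coupling. Here a higher order energy estimate extends it to all coercive drifts, but it yields only a finite growth rate.

Fractional-moment criteria are familiar from Anderson localisation [ASFH01]. The bootstrap is related to the classical proof that linear instability implies nonlinear instability [Hen81, Section 5.1].

**Notation.** Functions on $\mathbb T_L$ are regarded as periodic. The letters $\alpha,\alpha',\beta$ denote cell centres, $|\alpha-\beta|$ is their $\ell^\infty$ distance, and $B_r(\alpha)=\alpha+(-r,r)^2$. We write $\|\cdot\|_\alpha$ for the norm of $L^2(\square_\alpha)$, $\|\cdot\|_q$ for spatial $L^q$ norms, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The constants $c,C$ and the exponent $b$ vary between occurrences. They never depend on $L$, on cells, on integer times or on the perturbation, unless this is indicated.

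## 2 Stochastic objects and local solutions

### 2.1 Local solutions

Let $K$ be the heat kernel multiplied by a smooth cutoff which is radial in space, equal to one near the origin, and supported in $\{|t|\leqslant1,\ |x|\leqslant1/2\}$. Set $Z=\sqrt2K*\xi$. Then $(\partial_t-\Delta)Z=\sqrt2\xi+Y$, with $Y$ a smooth stationary Gaussian field. For every $\kappa>0$, the Wick powers $Z^{:k:}$, $k\in\mathbb N_0^N$, belong to $C(\mathbb R;\mathcal C^{-\kappa}_{\rm loc})$ and have moments of all orders; see [DPD03; TW18].

We fix $\kappa\in(0,1/9]$ small, depending only on $m'$. Take $\vartheta\in C_c^\infty(B_7(0))$ equal to one on $B_6(0)$, and put

$$\mathfrak A_{j,\alpha}:=1+\sup_{|t-j|\leqslant1}\Big(\|Y_t\|_{L^\infty(B_6(\alpha))}+\max_{|k|\leqslant m'}\|\vartheta(\cdot-\alpha)Z_t^{:k:}\|_{\mathcal C^{-\kappa}}\Big).$$

This variable has all moments, and its law does not depend on $j,\alpha,L$. Duality with $B^\kappa_{1,1}$ and interpolation give, for $u$ supported in $B_6(\alpha)$ and $|t-j|\leqslant1$,

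$$|\langle Z_t^{:k:},u\rangle|\leqslant C\,\mathfrak A_{j,\alpha}\|u\|_1^{1-\kappa}\|u\|_{W^{1,1}}^\kappa.\tag{2.1}$$

For a polynomial $\Pi$ and $\Phi=Z+\Psi$, set ${:}\Pi(\Phi){:}=\sum_kZ^{:k:}\partial^k\Pi(\Psi)/k!$.

**Definition 2.1.** *Let $I$ be an interval, $O$ an open set and $h$ a bounded measurable function. A solution on $I\times O$ with drift $F$ and forcing $h$ is a field $\Phi=Z+\Psi$ such that $\Psi$ and $\nabla\Psi$ are continuous on $I\times O$ and*

$$(\partial_t-\Delta)\Psi=-{:}F(\Phi){:}-Y+h\tag{2.2}$$

*in the sense of distributions. No initial or boundary condition is imposed. If no forcing is mentioned, then $h=0$. The size $\|h\|$ of the forcing is its space-time $L^2$ norm.*

The binomial formula for Wick powers allows any function in $C_tC^1$ to be moved from $Z$ to $\Psi$. This gives two properties.

- **Locality.** The solutions on $(s,t]\times O$ and their Wick polynomials are determined by the noise in $(s,t]\times(O+B_1(0))$. Indeed, the contribution of the earlier noise to $Z$ is smooth after time $s$.
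- **Shifts.** For almost every $\xi$ and every bounded $h$, replacing $\xi$ by $\xi+h$ has the same effect on solutions and their Wick polynomials as adding $\sqrt2h$ to the forcing.

All suprema below run over Borel families in Polish spaces. They are therefore measurable for the completed $\sigma$-algebra of the noise on which they depend.

On the torus, each initial value in $Z_j+C^1$ gives a unique global solution. It depends smoothly on the initial value, the forcing and the coefficients of the drift; see Appendix B.

### 2.2 The family of drifts

Let $F,G$ be coercive of degrees $m\leqslant m'$, and set

$$H=G_0+\delta G,\qquad\varepsilon=|G_0|+\delta,\qquad F_\theta=F+\theta H,\quad\theta\in[0,1].$$

We allow $H=0$. Define

$$W_\theta(x)=\langle x\rangle^{m+1}+\theta\delta\,\langle x\rangle^{m'+1},\qquad W_*(x)=\langle x\rangle^{6m'}.$$

From now on $\varepsilon\leqslant1$ is so small that, uniformly in $H$ and $\theta$,

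$$x\cdot F_\theta(x)\geqslant cW_\theta(x)-C,\qquad|\partial^kF_\theta(x)|\leqslant CW_\theta(x)\langle x\rangle^{-1-|k|}.\tag{2.3}$$

**Definition 2.2.** *A field is $\theta$-admissible at $(j,\alpha)$ if the following two conditions hold.*

*(a) It is a solution on $[j,j+1]\times B_4(\alpha)$ with drift $F_\theta$ and forcing of size at most one.*

*(b) For some $\theta'\in[\theta,1]$, its value at time $j$ agrees on $B_4(\alpha)$ with a convex combination of terminal values of solutions on $(j-1,j]\times B_5(\alpha)$ with drift $F_{\theta'}$ and forcings of size at most one.*

## 3 Energy and propagation estimates

Synchronisation is not assumed in this section.

### 3.1 A local energy inequality

We need bounds which are independent of the boundary values, as in [MW20], and which depend at most quadratically on the forcing.

**Lemma 3.1.** *Let $\Phi=Z+\Psi$ be a solution with drift $F_\theta$ and forcing $h$. Let $(W,q)$ be either $(W_\theta,2)$ or $(W_*,6m')$, and put*

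$$g(x)=W(x)\langle x\rangle^{-2},\qquad\mathsf d(\Psi)=g(\Psi)\big(|\nabla\Psi|^2+W_\theta(\Psi)\big).$$

*If $\Phi$ is defined on $(j-1,j]\times B_5(\alpha)$, then*

$$\int_{B_4(\alpha)}W(\Psi_j)\leqslant C\big(\mathfrak A_{j,\alpha}^b+\|h\|^q\big).\tag{3.1}$$

*If $\Phi$ is defined on $[j,T]\times B_4(\alpha)$ with $T\leqslant j+1$, then*

$$\sup_{t\in[j,T]}\int_{B_3(\alpha)}W(\Psi_t)+\int_j^T\!\!\int_{B_3(\alpha)}\mathsf d(\Psi)\leqslant C\Big(\int_{B_4(\alpha)}W(\Psi_j)+\mathfrak A_{j,\alpha}^b+\|h\|^q\Big).\tag{3.2}$$

**Proof.** For $\sigma\in[0,1/2]$, let $\mathcal Q_\sigma=[j-\sigma,j]\times B_{4+\sigma}(\alpha)$ in the first case and $\mathcal Q_\sigma=[j,T]\times B_{3+\sigma}(\alpha)$ in the second. Let $\Theta(\sigma)<\infty$ be the sum of $\iint_{\mathcal Q_\sigma}\mathsf d(\Psi)$ and the supremum of $\int W(\Psi)$ over the time slices of $\mathcal Q_\sigma$.

Fix $\sigma<\sigma'$ and put $\ell=\sigma'-\sigma$. Choose a cutoff $0\leqslant\zeta\leqslant1$ which equals one on $\mathcal Q_\sigma$ and vanishes near the lateral boundary of $\mathcal Q_{\sigma'}$, and in the first case also near its bottom. We may assume $|\partial_t\zeta|+|\nabla\zeta|+|\Delta\zeta|\leqslant C\ell^{-2}$.

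We have $D^2W\geqslant2gI$ and $\nabla W(x)=a(x)x$ with $2g\leqslant a\leqslant Cg$. Since $\partial_t\Psi\in L^2_tH^{-1}$ locally, we may test (2.2) with $\zeta\nabla W(\Psi)$. By (2.3),

$$\frac{\mathrm d}{\mathrm dt}\int\zeta W+c\int\zeta\,\mathsf d\leqslant\int\big[(\partial_t\zeta+\Delta\zeta)W+C\zeta g+\zeta\nabla W\cdot(h-Y)\big]-\sum_{|k|\geqslant1}\langle Z^{:k:},u_k\rangle,$$

where $u_k=\zeta\nabla W\cdot\partial^kF_\theta/k!$ and all functions are evaluated at $\Psi$.

Let $D=D(t)\geqslant1$ be the integral of $\mathsf d(\Psi)$ over the time slice of $\mathcal Q_{\sigma'}$. For some $\eta>0$ depending only on $m'$, and all $|k|\geqslant1$,

$$g+W+|\nabla W|+|\nabla W||\partial^kF_\theta|\leqslant CgW_\theta\langle x\rangle^{-1}\leqslant C(gW_\theta)^{1-\eta}.$$

In particular, $\|u_k\|_1\leqslant CD^{1-\eta}$. Moreover, $u_k$ is $\zeta$ times a polynomial in $\Psi$ with bounded coefficients, and $\|\Psi\|_{H^1}^2\leqslant D$ on the slice. Sobolev embedding gives $\|u_k\|_{W^{1,1}}\leqslant C\ell^{-2}D^{b_0}$ with $b_0=b_0(m')$. Take $\kappa\leqslant\eta/(2b_0)$. By (2.1), the terms not involving $h$ are bounded, for any $\tau>0$, by

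$$C\ell^{-2}\mathfrak A_{j,\alpha}D^{1-\eta/2}\leqslant\tau D+C_\tau(\mathfrak A_{j,\alpha}/\ell)^b.$$

The time integral of the forcing term is at most $\|h\|\,\|\nabla W(\Psi)\|_{L^2(\mathcal Q_{\sigma'})}$. We claim that the last norm is at most $C\Theta(\sigma')^{1-1/q}$. For $W=W_\theta$ this follows from $|\nabla W|^2\leqslant CgW_\theta$. For $W=W_*$ we use $|\nabla W|\leqslant CW^{1-1/q}$ and Ladyzhenskaya's inequality for $w=W(\Psi)^{1/2}$:

$$\|W(\Psi)\|_{L^2(\mathcal Q_{\sigma'})}\leqslant C\|w\|_{L^\infty_tL^2}\|w\|_{L^2_tH^1}\leqslant C\Theta(\sigma').$$

Integrating in time, using Young's inequality and taking $\tau$ small, we obtain

$$\Theta(\sigma)\leqslant\tfrac12\Theta(\sigma')+C(\mathfrak A_{j,\alpha}/\ell)^b+C\|h\|^q+CE_0.$$

Here $E_0=0$ in the first case and $E_0=\int_{B_4(\alpha)}W(\Psi_j)$ in the second. Iterate along $\sigma_i=(1-s^i)/2$, where $s<1$ satisfies $s^b>1/2$. The resulting series converges and gives the stated bounds on $\Theta(0)$. □

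The functions $W$ are convex, and $W_\theta\leqslant W_{\theta'}$ for $\theta\leqslant\theta'$. For an admissible field, (3.1) therefore bounds the initial term in (3.2). In particular, every field admissible at $(j,\alpha)$ satisfies

$$\sup_{t\in[j,j+1]}\int_{B_3(\alpha)}\langle\Psi_t\rangle^{6m'}+\int_j^{j+1}\!\!\int_{B_3(\alpha)}|\nabla\Psi|^2\leqslant C\mathfrak A_{j,\alpha}^b.\tag{3.3}$$

By (3.1) we also have $\mathfrak D_{s,j}(\alpha)\leqslant C\mathfrak A^b_{j,\alpha}$ for all $s\leqslant j-1$.

### 3.2 Exponential moments of the loss of dissipation

An *admissible potential* at $(j,\alpha)$ is a matrix-valued distribution

$$V=\int_0^1{:}DF_\theta(a\Phi+(1-a)\Phi'){:}\,\mathrm da,$$

where $\theta\in[0,1]$ and $\Phi,\Phi'$ are $\theta$-admissible at $(j,\alpha)$. Thus ${:}F_\theta(\Phi){:}-{:}F_\theta(\Phi'){:}=V(\Phi-\Phi')$. The case $\Phi=\Phi'$ gives the potential of the linearised equation. Define

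$$R_\alpha(V_t):=\sup_{\substack{\varphi\in H_0^1(B_1(\alpha))\\ \|\varphi\|_2=1}}\Big(-\langle V_t\varphi,\varphi\rangle-\tfrac12\|\nabla\varphi\|_2^2\Big)_+,\qquad\mathcal R_{j,\alpha}:=\sup_V\int_j^{j+1}R_\alpha(V_t)\,\mathrm dt,$$

with the second supremum over admissible potentials.

**Proposition 3.2.** *For every $p<\infty$ there is $C_p$ such that, for every finite set $\mathsf S$ of pairs $(j,\alpha)$,*

$$\mathbb E\exp\Big(p\sum_{(j,\alpha)\in\mathsf S}\mathcal R_{j,\alpha}\Big)\leqslant C_p^{|\mathsf S|}.$$

**Proof.** Use the notation of Lemma 3.1 with $W=W_\theta$. Put $D=\int_{B_3(\alpha)}(\mathsf d(\Psi)+\mathsf d(\Psi'))$ and $\bar g=g(\Psi)+g(\Psi')$. For $r=2+1/(m'-1)$ we have $g^r\leqslant Cg^2\langle x\rangle^2=CgW_\theta$. Hence $\|\bar g\|_r\leqslant CD^{1/r}$, with norms taken over $B_3(\alpha)$.

By (2.3), each coefficient $f=\partial^kDF_\theta(a\Psi+(1-a)\Psi')$ satisfies

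$$|f|\leqslant C\bar g,\qquad|\nabla f|\leqslant C\bar g\,(|\nabla\Psi|+|\nabla\Psi'|).$$

Let $\|\varphi\|_2=1$ and $X=\|\varphi\|_{H^1}$. Then $\|\varphi\|_4^2\leqslant CX$, and $\|\varphi\|_s\leqslant C_sX$ for all $s<\infty$. Since $r>2$, Hölder's inequality gives

$$\|\varphi\cdot f\varphi\|_1\leqslant CD^{1/r}X,\qquad\|\varphi\cdot f\varphi\|_{W^{1,1}}\leqslant CDX^2.$$

By (2.1) and Young's inequality,

$$|\langle V_t\varphi,\varphi\rangle|\leqslant C\mathfrak A_{j,\alpha}D^{1/r+\kappa}X^{1+\kappa}\leqslant\tfrac12X^2+C\big(\mathfrak A_{j,\alpha}D^{1/r+\kappa}\big)^{2/(1-\kappa)}.$$

For small $\kappa$ the last exponent of $D$ is less than one. Consequently, $R_\alpha(V_t)\leqslant\tau D+C_\tau\mathfrak A_{j,\alpha}^b$ for every $\tau>0$.

Now let $h$ be bounded. Regard the fields admissible for the noise $\xi+h$ as solutions for the noise $\xi$ with additional forcing $\sqrt2h$. The preceding estimate applies to them, and (3.1)–(3.2) with $q=2$ bound $\int D\,\mathrm dt$. After renaming $\tau$, we get

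$$\mathcal R_{j,\alpha}(\xi+h)\leqslant C_\tau\mathfrak A_{j,\alpha}(\xi)^b+\tau\|h\|^2_{L^2([j-1,j+1]\times B_5(\alpha))}.$$

These cylinders have bounded overlap. Choosing $\tau$ small depending on $p$, we find that $\mathcal X=\min(M,p\sum_{\mathsf S}\mathcal R_{j,\alpha})$ satisfies, for any $M>0$,

$$\mathcal X(\xi+h)\leqslant\mathcal Y(\xi)+\tfrac12\|h\|^2,\qquad\mathcal Y:=C_p\sum_{\mathsf S}\mathfrak A_{j,\alpha}^b.$$

Expand $\xi$ in an orthonormal basis of bounded functions. Let $\mathcal X_n,\mathcal Y_n\colon\mathbb R^n\to\mathbb R$ be obtained by integrating out all but the first $n$ coordinates. Then $\mathcal X_n(y+z)\leqslant\mathcal Y_n(y)+|z|^2/2$ for almost every $y$ and every $z$. For a Brownian motion $\mathsf B$ in $\mathbb R^n$, the Boué–Dupuis formula [BD98] gives

$$\log\mathbb Ee^{\mathcal X_n(\mathsf B_1)}=\sup_{u\text{ adapted}}\mathbb E\Big[\mathcal X_n\Big(\mathsf B_1+\int_0^1u\Big)-\frac12\int_0^1|u|^2\Big]\leqslant\mathbb E\mathcal Y\leqslant C_p|\mathsf S|.$$

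Let $n\to\infty$, using martingale convergence, and then let $M\to\infty$. □

### 3.3 The propagation kernel

Fix translates $\chi_\alpha\in C_c^\infty(B_1(\alpha))$ of one function, with $\sum_\alpha\chi_\alpha^2=1$. Set

$$[v]_{j,\alpha}:=\sup_{t\in[j,j+1]}\|v_t\|_{L^2(B_1(\alpha))}+\|v\|_{L^2([j,j+1];H^1(B_1(\alpha)))}.$$

A *kernel* is a nonnegative random matrix indexed by the cells of $\mathbb T_L$. Kernels are multiplied as matrices and compared entrywise. We write $J(\beta,\alpha)=1_{\{|\alpha-\beta|\leqslant1\}}$.

**Proposition 3.3.** *There are kernels $\mathcal K_j$ such that, for all $p<\infty$ and $n\geqslant1$,*

$$\|(\mathcal K_{j+n-1}\cdots\mathcal K_j)(\beta,\alpha)\|_{L^p(\mathbb P)}\leqslant C_p^n\,e^{-|\alpha-\beta|},\tag{3.4}$$

*and with the following property. Let $v\in C_tL^2\cap L^2_tH^1$ solve $(\partial_t-\Delta)v=-Vv+S$ on $[j,j+1]\times\mathbb T_L$. Suppose that, on each $B_1(\alpha)$, either $v$ vanishes or $V$ is an admissible potential at $(j,\alpha)$. Then*

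$$[v]_{j,\beta}\leqslant\sum_\alpha\mathcal K_j(\beta,\alpha)\big(\|v_j\|_\alpha+\|\chi_\alpha S\|_{L^2([j,j+1];H^{-1})}\big).\tag{3.5}$$

**Proof.** Put $e_\alpha=\|\chi_\alpha v\|_2^2$. Test the equation with $\chi_\alpha^2v$ and use

$$\langle\nabla v,\nabla(\chi_\alpha^2v)\rangle=\|\nabla(\chi_\alpha v)\|_2^2-\||\nabla\chi_\alpha|v\|_2^2.$$

With $R_\alpha$ read as zero where $v$ vanishes, this yields

$$\partial_te_\alpha+\tfrac12\|\chi_\alpha v\|_{H^1}^2\leqslant2R_\alpha(V_t)e_\alpha+C(Je)_\alpha+2\|\chi_\alpha S\|^2_{H^{-1}}.\tag{3.6}$$

Call $\omega=(\omega_0,\ldots,\omega_l)$ a walk of length $|\omega|=l$ if $|\omega_{i+1}-\omega_i|\leqslant1$ for all $i$. Let $\mathcal R_j(\omega)$ be the sum of $\mathcal R_{j,\alpha}$ over the distinct cells that it visits. Put $y_\alpha=e_\alpha(j)+2\int_j^{j+1}\|\chi_\alpha S\|_{H^{-1}}^2$.

Solve (3.6) by variation of constants and iterate in the term $Je$. The integrating factors belong to disjoint time intervals, so

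$$\sup_te_\beta(t)\leqslant\sum_{\omega:\,\omega_0=\beta}\frac{C^{|\omega|}}{|\omega|!}\,e^{2\mathcal R_j(\omega)}\,y_{\omega_{|\omega|}}.$$

Integrating (3.6) also gives

$$\int_j^{j+1}\|\chi_\beta v\|_{H^1}^2\leqslant2y_\beta+C(1+\mathcal R_{j,\beta})\sup_t(Je)_\beta.$$

Take square roots and pass to the norms in (3.5) using $\sum\chi_\alpha^2=1$. This adds at most three steps to each walk. Hence (3.5) holds, for large $C$, with

$$\mathcal K_j(\beta,\alpha):=\sum_{\omega\colon\beta\to\alpha}\frac{C^{|\omega|+1}}{\sqrt{|\omega|!}}\,e^{2\mathcal R_j(\omega)}.$$

The product in (3.4) is a sum over $n$ concatenated walks, with lengths $l_i$ satisfying $\sum l_i\geqslant|\alpha-\beta|$. They visit at most $\sum(l_i+1)$ space-time cells. By Minkowski's inequality and Proposition 3.2, the left-hand side of (3.4) is at most

$$e^{-|\alpha-\beta|}\Big(\sum_{l\geqslant0}\frac{(9eC_p)^{l+1}}{\sqrt{l!}}\Big)^n.\qquad\square$$

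The source terms below are handled by Lemma A.1. It states that, for $\Phi$ admissible at $(j,\alpha)$ and a polynomial $\Pi$ of degree at most $m'$,

$$\|\chi_\alpha\,{:}\Pi(\Phi){:}\,vw\|_{L^2([j,j+1];H^{-1})}\leqslant C|\Pi|\,\mathfrak A_{j,\alpha}^b[v]_{j,\alpha}[w]_{j,\alpha}.\tag{3.7}$$

We write $\mathfrak A_j^b$ for the diagonal kernel with entries $\mathfrak A_{j,\alpha}^b$.

## 4 Fractional moments of the linearised flow

### 4.1 A finite-size criterion

Let $\mathfrak S_j^\theta$ be the convex hull of the terminal values of all solutions on $(j-1,j]\times\mathbb T_L$ with drift $F_\theta$ and forcing of size at most one. A *$(\theta,j)$-trajectory* is a solution on $[j,\infty)\times\mathbb T_L$ with drift $F_\theta$, initial value in $\mathfrak S_j^\theta$, and a forcing of size at most one which vanishes after time $j+1$. For every integer $k\geqslant j$, it is $\theta$-admissible at all $(k,\alpha)$ and restricts to a $(\theta,k)$-trajectory.

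Let $U^\Phi_{s,t}$ be the propagator on $L^2(\mathbb T_L)$ of the equation $(\partial_t-\Delta)v=-{:}DF_\theta(\Phi){:}\,v$. Define

$$\Lambda^\theta_{j,k}(\beta,\alpha):=\sup_\Phi\|1_{\square_\beta}U^\Phi_{j,k}1_{\square_\alpha}\|_{L^2\to L^2},$$

with the supremum over $(\theta,j)$-trajectories. This kernel is determined by the noise during $(j-1,k]$, and its law depends on $j,k$ only through $k-j$. For $j\leqslant k\leqslant l$,

$$\Lambda^\theta_{j,l}\leqslant\Lambda^\theta_{k,l}\Lambda^\theta_{j,k},\qquad\Lambda^\theta_{j,j+1}\leqslant\mathcal K_j.\tag{4.1}$$

**Proposition 4.1.** *Suppose that there are $p\in(0,1]$ and $n\in\mathbb N$ such that*

$$\sum_\alpha\big(\mathbb E\,\Lambda^1_{0,n}(\beta,\alpha)^p\big)^{1/2}\leqslant\frac12\qquad\text{for all }\beta\text{ and }L\geqslant L_0.\tag{4.2}$$

*Then $F_1$ is synchronising, with constants that depend on $H$ only through $p$ and $n$.*

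**Proof.** Given two solutions on $(-1,kn]$, the segment joining their values at time zero lies in $\mathfrak S_0^1$. Differentiating the flow along this segment and using (4.1) gives, with $\alpha_k=\beta$,

$$\mathfrak D_{-1,kn}(\beta)\leqslant\sum_{\alpha_0,\ldots,\alpha_{k-1}}\mathfrak D_{-1,0}(\alpha_0)\prod_{i=0}^{k-1}\Lambda^1_{in,(i+1)n}(\alpha_{i+1},\alpha_i).$$

Give the factor $\mathfrak D_{-1,0}$ the index $i=-1$. Factors whose indices have the same parity depend on the noise in disjoint time intervals, and so are independent. Raise the inequality to the power $p/2$, use subadditivity, and separate the two parities by Cauchy–Schwarz. By (4.2),

$$\mathbb E\,\mathfrak D_{-1,kn}(\beta)^{p/2}\leqslant C\,2^{-k}.$$

The second moment of $\mathfrak D_{-1,kn}(\beta)$ is bounded uniformly, by (3.1). Hölder's inequality therefore gives exponential decay of the first moment. Finally, $\mathbb E\mathfrak D_{0,t}=\mathbb E\mathfrak D_{-t,0}$ is nonincreasing in $t$. This proves (1.4). □

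### 4.2 From synchronisation to contraction

For a kernel $M$ and $p\in(0,1]$, set

$$\mathsf N_p(M):=\sup_{\alpha,\beta}e^{p|\alpha-\beta|}\|M(\beta,\alpha)\|_{L^p(\mathbb P)}.$$

This quantity is nondecreasing in $p$. Write $M\circ M'$ for the entrywise product. Hölder's inequality and subadditivity of $x\mapsto x^p$ give

$$\mathsf N_{p/2}(MM')+\mathsf N_{p/2}(M\circ M')\leqslant C_p\mathsf N_p(M)\mathsf N_p(M'),\qquad\mathsf N_p\Big(\sum_iM_i\Big)^p\leqslant\sum_i\mathsf N_p(M_i)^p.\tag{4.3}$$

For the matrix product one uses

$$\sum_{\alpha'}e^{-p^2(|\beta-\alpha'|+|\alpha'-\alpha|)/2}\leqslant C_pe^{-p^2|\alpha-\beta|/4}.$$

In the same way, the diagonal kernel formed by the row sums of $M$ has $\mathsf N_p$ at most $C_p\mathsf N_p(M)$, and

$$\sup_{\alpha,\beta}\|(MM')(\beta,\alpha)\|_{L^{p/2}(\mathbb P)}\leqslant C_p\,\mathsf N_p(M')\sup_{\alpha,\beta}\|M(\beta,\alpha)\|_{L^p(\mathbb P)}.\tag{4.4}$$

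None of these bounds requires independence.

**Proposition 4.2.** *Suppose that $F$ satisfies (1.4). Then there are $p\in(0,1]$ and $C$ such that*

$$\mathsf N_p(\Lambda^0_{0,n})\leqslant Ce^{-\gamma n/4}\qquad\text{for all }n\geqslant0,\ L\geqslant L_0.$$

**Proof.** Write $\Lambda=\Lambda^0$. Call $\rho\in\mathbb R$ a *growth bound* if there are $p\in(0,1]$ and $C$ such that $\mathsf N_p(\Lambda_{0,n})\leqslant Ce^{\rho n}$ for all $n\geqslant0$ and $L\geqslant L_0$. A growth bound exists by (4.1) and (3.4). We shall prove that

$$\rho\geqslant0\text{ is a growth bound}\quad\Longrightarrow\quad\rho-\gamma/4\text{ is a growth bound}.\tag{4.5}$$

Finitely many applications of (4.5) show that $0$ is a growth bound, and one more proves the proposition. Fix a growth bound $\rho\geqslant0$ with exponent $p$. It suffices to consider $n\geqslant3$.

*Step 1. Reduction to a forcing.* For a $(0,0)$-trajectory $\Phi$, put

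$$\mathcal L^\Phi h=\int_1^2U^\Phi_{t,n}h_t\,\mathrm dt.$$

Let $\Gamma_n(\beta,\alpha')$ be the supremum of $\|\mathcal L^\Phi h\|_\beta$ over these trajectories and over all $h$ of size one supported in $[1,2]\times\square_{\alpha'}$. By density we may restrict to bounded $h$.

If $v_t=U^\Phi_{0,t}v_0$, then $v_n=U^\Phi_{t,n}v_t$ for every $t\in[1,2]$. Averaging over $t$ gives $v_n=\mathcal L^\Phi v$. Splitting $v$ into cells and using (3.5) twice, we obtain

$$\Lambda_{0,n}\leqslant\Gamma_n\mathcal K_1\mathcal K_0.\tag{4.6}$$

*Step 2. The second derivative.* Fix $\Phi,\alpha',h$ as above. For $\tau\in[0,1]$, let $\Phi^\tau$ be the solution started from $\Phi_1$ at time one with forcing $\tau h$. It is a $(0,1)$-trajectory, and $\Phi^0=\Phi$ on $[1,\infty)$.

The derivatives $y=\partial_\tau\Phi^\tau$ and $z=\partial_\tau^2\Phi^\tau$ vanish at time one. They solve the linearised equation along $\Phi^\tau$ with sources $h$ and $-{:}D^2F(\Phi^\tau){:}(y,y)$, respectively. By (3.5), $[y]_{j,\beta}\leqslant M_j(\beta,\alpha')$, where

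$$M_1=\mathcal K_1J,\qquad M_j=\mathcal K_j\Lambda_{2,j}\mathcal K_1J\quad(j\geqslant2).$$

Split the source of $z$ into unit time intervals. Apply (3.5) and (3.7) on each interval, and propagate the result to time $n$. Uniformly in $\Phi$, $h$ and $\tau$, this gives

$$\|z_n\|_\beta\leqslant\Xi_n(\beta,\alpha'),\qquad\Xi_n:=C\sum_{j=1}^{n-1}\Lambda_{j+1,n}\,\mathcal K_j\,\mathfrak A_j^b\,(M_j\circ M_j).$$

Each summand has a bounded number of factors. By (4.3), there is $p'>0$, depending only on $p$, such that the $j$-th summand has $\mathsf N_{p'}$ at most $Ce^{\rho(n-j)+2\rho j}$. Since $\rho\geqslant0$,

$$\mathsf N_{p'}(\Xi_n)\leqslant Cn^{1/p'}e^{2\rho n}.$$

*Step 3. Interpolation.* Both $\Phi^\tau$ and $\Phi$ are unforced on $(2,n]$, so $\|\Phi^\tau_n-\Phi_n\|_\beta\leqslant\mathfrak D_{2,n}(\beta)$. At $\tau=0$ we have $y_n=\mathcal L^\Phi h$. Taylor's formula yields

$$\Gamma_n(\beta,\alpha')\leqslant\tau^{-1}\mathfrak D_{2,n}(\beta)+\tau\,\Xi_n(\beta,\alpha'),\qquad0<\tau\leqslant1.$$

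Choose $\tau=e^{-(\rho+\gamma/2)n}$. By (1.4), (4.6) and (4.4),

$$\|\Lambda_{0,n}(\beta,\alpha)\|_{L^{p'/2}(\mathbb P)}\leqslant Cn^{1/p'}e^{(\rho-\gamma/2)n}.$$

By (3.4), the same norm is at most $C^ne^{-|\alpha-\beta|}$. Take the geometric mean of these two bounds, with weights $1-s$ and $s$. For small $s>0$ the result is at most $Ce^{(\rho-\gamma/4)n-s|\alpha-\beta|}$. This proves (4.5), with exponent $\min(s,p'/2)$. □

### 4.3 Perturbation of the drift

**Proposition 4.3.** *If $F$ is synchronising, there are $p,n$ and $\varepsilon_0>0$ such that (4.2) holds whenever $\varepsilon\leqslant\varepsilon_0$.*

**Proof.** Let $\Phi^1$ be a $(1,0)$-trajectory. Let $\Phi^\theta$ be the solution with the same initial value and forcing, but with drift $F_\theta$. It is $\theta$-admissible at $(j,\alpha)$ for all $j\geqslant0$, where for $j=0$ we take $\theta'=1$ in Definition 2.2. Moreover, $\Phi^0$ restricts to a $(0,1)$-trajectory.

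Let $v_0$ be smooth, supported in $\square_\alpha$ and of unit $L^2$ norm. Put $v^\theta_t=U_{0,t}^{\Phi^\theta}v_0$. Then

$$\|v_n^0\|_\beta\leqslant(\Lambda^0_{1,n}\mathcal K_0)(\beta,\alpha).$$

The functions $y=\partial_\theta\Phi^\theta$ and $\partial_\theta v^\theta$ vanish at time zero. They solve the linearised equation along $\Phi^\theta$ with respective sources

$$-{:}H(\Phi^\theta){:}\qquad\text{and}\qquad-{:}DH(\Phi^\theta){:}\,v^\theta-{:}D^2F_\theta(\Phi^\theta){:}(y,v^\theta).$$

Set $M=\sum_{0\leqslant i\leqslant j<n}\mathcal K_j\cdots\mathcal K_i\,\mathfrak A_i^b$, and let $\bar M$ be the diagonal kernel of its row sums. Since $|H|\leqslant C\varepsilon$, the bounds (3.5) and (3.7) give, for $0\leqslant j<n$,

$$[v^\theta]_{j,\beta}\leqslant M(\beta,\alpha),\qquad[y]_{j,\beta}\leqslant C\varepsilon\bar M(\beta,\beta),\qquad\|\partial_\theta v_n^\theta\|_\beta\leqslant C\varepsilon\big(M(I+\bar M)M\big)(\beta,\alpha).$$

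Integrating over $\theta$ and taking suprema, we find

$$\Lambda^1_{0,n}\leqslant\Lambda^0_{1,n}\mathcal K_0+C\varepsilon M(I+\bar M)M.$$

By Proposition 4.2, (3.4) and (4.3), there is $p>0$, independent of $n$ and $H$, such that

$$\mathsf N_p(\Lambda^1_{0,n})\leqslant Ce^{-\gamma n/4}+C_n\varepsilon.$$

The left-hand side of (4.2) is at most $C_p\mathsf N_p(\Lambda^1_{0,n})^{p/2}$. Choose first $n$ large and then $\varepsilon_0$ small. □

## 5 Localisation and the reference model

### 5.1 Loss of memory of the boundary values

Let $\mathfrak D^{\rm loc}_n(\alpha)$ be the supremum of $\|\Phi_0-\Phi_0'\|_\alpha$ over pairs of solutions on $(-n,0]\times B_n(\alpha)$. By locality, its law is the same on the plane and on every torus with $L\geqslant2n+4$.

**Proposition 5.1.** *Suppose that the drift $F_1$ satisfies $\mathbb E\mathfrak D_{0,n}(\alpha)\leqslant CLe^{-\gamma n}$ for all $n\geqslant1$ and $L\geqslant L_0$. Then $\mathbb E\mathfrak D_n^{\rm loc}(\alpha)\leqslant Ce^{-cn}$ for all $n\geqslant5$.*

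**Proof.** By (3.1) we may assume that $n$ is large. We centre the box at the origin, write $B_r=B_r(0)$, and work on $\mathbb T_L$ with $L=2n+4$. Fix an integer $1\leqslant k<n$ and a solution $\Phi=Z+\Psi$ on $(-n,0]\times B_n$.

Let $\tilde\Phi=Z+\tilde\Psi$ be a solution on $[-k,0]\times\mathbb T_L$ with $\tilde\Psi_{-k}=\Psi_{-k}$ on $B_{n-1}$. Both fields are admissible at $(j,\alpha)$ whenever $-k\leqslant j<0$ and $|\alpha|\leqslant n-5$.

Take $\zeta\in C_c^\infty(B_{n-6})$ equal to one on $B_{n-7}$, with derivatives bounded uniformly in $n$. Put $u=\Psi-\tilde\Psi$. Then $v=\zeta u$ vanishes at time $-k$ and satisfies the hypotheses of Proposition 3.3, with

$$S=u\,\Delta\zeta-2\sum_{i=1}^2\partial_i(u\,\partial_i\zeta).$$

We have $\chi_\alpha S=0$ unless $n-8\leqslant|\alpha|\leqslant n-5$. For these cells, (3.3) gives $\|\chi_\alpha S\|_{L^2([j,j+1];H^{-1})}\leqslant C\mathfrak A_{j,\alpha}^b$. Iterating (3.5), we obtain

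$$\|\Phi_0-\tilde\Phi_0\|_{L^2(\square_0)}\leqslant\mathcal E:=C\sum_{j=-k}^{-1}\ \sum_{|\alpha|\geqslant n-8}(\mathcal K_{-1}\cdots\mathcal K_j)(0,\alpha)\,\mathfrak A_{j,\alpha}^b.$$

The variable $\mathcal E$ does not depend on $\Phi$, and $\mathbb E\mathcal E\leqslant C^ke^{-n/2}$ by (3.4). Since $\mathfrak D_n^{\rm loc}(0)\leqslant2\mathcal E+\mathfrak D_{-k,0}(0)$, the claim follows on taking $k=\lfloor sn\rfloor$ with $s>0$ small. □

### 5.2 The scalar model

Let $N=1$ and let $P$ be confining. Write $\mathcal P_t$ for the Langevin semigroup on $\mathbb T_L$ and $\mathrm{Ent}$ for relative entropy. We use the uniform logarithmic Sobolev inequality in the following form: there is $\gamma_0>0$ such that

$$\mathrm{Ent}(\pi\mathcal P_t\,|\,\nu_L^P)\leqslant e^{-\gamma_0t}\,\mathrm{Ent}(\pi\,|\,\nu_L^P)\tag{5.1}$$

for all probability measures $\pi$, all $t\geqslant0$ and all large $L$.

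For $P=\frac\lambda4x^4+\frac\mu2x^2$ with $\lambda>0$ and $\mu>\mu_c(\lambda)$, (5.1) holds by [BD24, Theorem 1.1], in the continuum form given in [BDW25, Section 2]. The counterterm in [BDW25] differs from ours by a constant, which shifts $\mu$ and $\mu_c$ equally. This is our only input from the theory of the quartic model.

The next proof follows the Holley–Stroock scheme of [BDW25; PW26], combined with order preservation as in [GT20].

**Proposition 5.2.** *If $N=1$ and (5.1) holds, then $F(x)=x+P'(x)$ is synchronising.*

**Proof.** Take $H=0$. For $M\in\mathbb R$, let $\Phi^M$ be the solution started from $Z_0+M$ at time zero. Let $\Phi'$ be the stationary solution whose initial value has law $\nu_L^P$ and is independent of the noise.

*Step 1. Entropy at time two.* For $a\in[0,1]$, let $X^a$ be the solution on $[1,2]$ started from $a\Phi^M_1+(1-a)\Phi'_1\in\mathfrak S_1^0$. The process $X_t:=X_t^{t-1}$ satisfies $X_1=\Phi_1'$ and $X_2=\Phi^M_2$. It is a solution with the adapted forcing

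$$u_t=U_{1,t}^{X^a}(\Phi_1^M-\Phi'_1)\big|_{a=t-1}.$$

By (3.1), (3.5) and (3.4), we have $\mathbb E\int_1^2\|u_t\|_2^2\,\mathrm dt\leqslant CL^2$, uniformly in $M$.

Thus $\Phi^M_2$ and $\Phi_2'$ are the images of $(\Phi_1',\xi+u/\sqrt2)$ and $(\Phi_1',\xi)$ under the same solution map. An adapted shift $h$ of white noise has relative entropy at most $\frac12\mathbb E\|h\|^2$; see [Leh13, Proposition 1]. Apply this conditionally on the past at time one. Since measurable maps decrease relative entropy,

$$\mathrm{Ent}(\mathrm{Law}\,\Phi_2^M\,|\,\nu_L^P)\leqslant CL^2.$$

By (5.1) and Pinsker's inequality,

$$\|\mathrm{Law}\,\Phi_n^M-\nu_L^P\|_{\rm TV}\leqslant CLe^{-\gamma_0n/2},\qquad n\geqslant2.\tag{5.2}$$

*Step 2. Order.* The difference of two solutions solves a scalar linear equation. Testing it with its negative part and applying Gronwall's lemma shows that the flow preserves order. Hence $w^M=\Phi^M_n-\Phi_n^{-M}$ is nonnegative and nondecreasing in $M\geqslant0$. Every solution on $(-1,n]\times\mathbb T_L$ has bounded $\Psi_0$, so

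$$\mathfrak D_{-1,n}(\alpha)\leqslant\sup_M\|w^M\|_\alpha.$$

Choose a smooth $\chi$ with $1_{\square_\alpha}\leqslant\chi\leqslant1_{B_1(\alpha)}$. By (3.1), the variables $\langle\Phi_n^{\pm M},\chi\rangle$ and $\|w^M\|_{L^4(\square_\alpha)}$ have uniformly bounded second moments. Together with (5.2), this gives

$$\mathbb E\|w^M\|_{L^1(\square_\alpha)}\leqslant\mathbb E\langle\Phi_n^M,\chi\rangle-\mathbb E\langle\Phi_n^{-M},\chi\rangle\leqslant CL^{1/2}e^{-\gamma_0n/4}.$$

Now use $\|w\|_2\leqslant\|w\|_1^{1/3}\|w\|_4^{2/3}$, Hölder's inequality and monotone convergence. We obtain

$$\mathbb E\mathfrak D_{0,n}(\alpha)\leqslant CLe^{-\gamma_0n/12}.\tag{5.3}$$

*Step 3. Removal of the volume factor.* If $L<2n+4$, then (5.3) is already at most $Ce^{-cn}$. If $L\geqslant2n+4$, then $\mathfrak D_{-n,0}\leqslant\mathfrak D_n^{\rm loc}$, and Proposition 5.1 applies by (5.3). □

## 6 Proof of the mass gap

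**Proof of Theorem 1.3.** Work on the plane, or on a torus with $L\geqslant2n+4$, and let $n\geqslant8$. For each $\alpha$, periodise the restriction of the noise to $B_{n+2}(\alpha)$. Solve (2.2) on the resulting torus, starting from zero at time $-n$, and call the remainder $\Psi^{\alpha,n}$. By locality, $Z+\Psi^{\alpha,n}$ is a solution on $(-n,0]\times B_n(\alpha)$ for the original noise. Set

$$\Phi^{(n)}:=Z_0+\sum_\alpha1_{\square_\alpha}\Psi_0^{\alpha,n}.$$

For an observable $f$ on $A$, the variable $f(\Phi^{(n)})$ depends only on the noise within distance $n+2$ of $A$. If $\Phi$ is any solution on the whole plane or torus during $(-n,0]$, then Proposition 5.1 gives

$$\mathbb E|f(\Phi_0)-f(\Phi^{(n)})|\leqslant\sum_{\square_\alpha\subset A}\mathbb E\mathfrak D_n^{\rm loc}(\alpha)\leqslant C|A|e^{-cn}.\tag{6.1}$$

On the plane, $\|\Phi^{(n')}-\Phi^{(n)}\|_\alpha\leqslant\mathfrak D_n^{\rm loc}(\alpha)$ for $n'\geqslant n$. Hence $\Phi^{(n)}$ converges almost surely to a field $\Phi^*$, and (6.1) holds with $\Phi^*$ in place of $\Phi_0$. Let $\nu$ be the law of $\Phi^*$.

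By Proposition 5.1, $\Phi^*$ is also the limit at time zero of any sequence of solutions whose domains exhaust $(-\infty,0]\times\mathbb R^2$. This description is covariant under isometries of the plane, so $\nu$ is Euclidean invariant. The bound on $\mathbb Ef(\Phi_t)-\nu(f)$ follows from (6.1) and a time shift.

For fixed $A$ and $n$, the law of $f(\Phi^{(n)})$ on a sufficiently large torus equals its law on the plane. Applying (6.1) to stationary solutions gives $\limsup_L|\nu_L(f)-\nu(f)|\leqslant C|A|e^{-cn}$ for every $n$. Hence $\nu_L(f)\to\nu(f)$.

It remains to prove (1.2). We may assume $d(A,A')\geqslant20$. Put $n=\lfloor d(A,A')/2\rfloor-2$, so that $2n+4\leqslant L$ on the torus. The variables $f(\Phi^{(n)})$ and $f'(\Phi^{(n)})$ depend on the noise in disjoint regions, and are therefore independent. Since $|f|,|f'|\leqslant1$, the bound (1.2) follows from (6.1). □

**Proof of Theorem 1.1.** The drift with components $x_i+\mu_ix_i+\lambda_ix_i^3$ is coercive of degree three. Its solutions are $N$-tuples of scalar solutions, so it is synchronising by Proposition 5.2.

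Apply Theorem 1.2 to the perturbation $\delta\nabla Q$. If $\deg Q\leqslant4$, it plays the role of $G_0$. Otherwise we take $G=\nabla Q$, which is coercive by Euler's identity. Thus $x+\nabla P(x)$ satisfies (1.4), with constants uniform in $\delta\in[0,\delta_0]$. Since $\nu_L^P$ is stationary, Theorem 1.3 gives (i) and (ii). The constants are uniform in $\delta$, because those of Section 3 are.

For (iii), let $f$ be an observable on $\mathbb T_L$. By (1.4),

$$\|\mathcal P_nf-\nu_L^P(f)\|_{L^2(\nu_L^P)}\leqslant CL^2e^{-cn}.$$

The semigroup is self-adjoint. The spectral measure of $f-\nu_L^P(f)$ for its nonnegative generator is therefore supported in $[c,\infty)$. Observables span a dense subspace of $L^2(\nu_L^P)$, so the gap is at least $c$. □

## Appendix A A product estimate

**Lemma A.1.** *The bound (3.7) holds for all scalar functions $v,w$ for which its right-hand side is finite, including constants. For vector-valued functions it applies componentwise.*

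**Proof.** Normalise $[v]_{j,\alpha}=[w]_{j,\alpha}=1$, write $\mathfrak A=\mathfrak A_{j,\alpha}$, and assume that the largest coefficient $|\Pi|$ equals one. All norms are taken over $B_1(\alpha)$. Put

$$f=\partial^k\Pi(\Psi_t),\qquad X(t)=1+\|v_t\|_{H^1}+\|w_t\|_{H^1}+\|\nabla\Psi_t\|_2.$$

By (3.3) and Hölder's inequality,

$$\|f\|_6\leqslant C\mathfrak A^b,\qquad\|\nabla f\|_{3/2}\leqslant C\mathfrak A^bX,\qquad\int_j^{j+1}X^2\,\mathrm dt\leqslant C\mathfrak A^b.$$

Let $\|\psi\|_{H^1}\leqslant1$ and $u=\chi_\alpha fvw\psi$. The Gagliardo–Nirenberg inequality gives $\|v\|_3+\|w\|_3\leqslant CX^{1/3}$. Therefore

$$\|u\|_1\leqslant C\|f\|_6\|v\|_3\|w\|_3\|\psi\|_6\leqslant C\mathfrak A^bX^{2/3}.$$

The Leibniz rule and the embedding $H^1\subset L^9$ give $\|u\|_{W^{1,1}}\leqslant C\mathfrak A^bX^3$. By (2.1) and $\kappa\leqslant1/9$,

$$|\langle Z_t^{:k:},u\rangle|\leqslant C\mathfrak A^bX^{2/3+3\kappa}\leqslant C\mathfrak A^bX.$$

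Sum over $k$, take the supremum over $\psi$, and integrate the square in time. □

## Appendix B The equation on the torus

The right-hand side of (2.2) is a polynomial map from $C^1(\mathbb T_L)$ to $\mathcal C^{-\kappa}(\mathbb T_L)$. Moreover,

$$\|e^{t\Delta}\|_{\mathcal C^{-s}\to C^1}\leqslant C_st^{-(1+s)/2},\qquad s>0,\quad0<t\leqslant1.$$

The contraction principle gives a unique local solution in $C_tC^1$. The implicit function theorem gives smooth dependence on the initial value, the bounded forcing and the coefficients.

To exclude blow-up during $[j,j+1]$, note that (3.2) bounds $\Psi_t$ in $L^{6m'}$. For $f=\partial^kF_\theta(\Psi_t)$ it follows that $\|f\|_6\leqslant C$ and $\|f\|_{W^{1,6}}\leqslant C(1+\|\Psi_t\|_{C^1})$, where $C$ may now depend on $L$, the data and the noise. By interpolation,

$$\|f\|_{B^{2\kappa}_{6,\infty}}\leqslant C(1+\|\Psi_t\|_{C^1})^{2\kappa}.$$

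The same bound holds for $Z^{:k:}f$ in $B^{-\kappa}_{6,\infty}\subset\mathcal C^{-\kappa-1/3}$. Duhamel's formula then gives

$$\sup_t\|\Psi_t\|_{C^1}\leqslant C\big(1+\sup_t\|\Psi_t\|_{C^1}\big)^{2\kappa}$$

on every compact interval of existence in $[j,j+1]$. Since $2\kappa<1$, the solution is global. A potential in $C_t\mathcal C^{-\kappa}$ is infinitesimally form bounded by (2.1), so the linearised equation is well posed in $C_tL^2\cap L^2_tH^1$.

We also use the standard fact that, for confining $P$, the dynamic started from $\nu_L^P$ is stationary and reversible [DPD03; TW18]. At positive times its paths are solutions in the sense of Definition 2.1. The references treat scalar fields, but the usual argument does not depend on $N$. The Galerkin approximations are reversible gradient diffusions and converge by the local theory. Their densities converge by Nelson's estimate, which requires only positivity of the top-degree part of $P$.
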